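\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PSU}{\mathrm{PSU}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
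\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title{Projective Spaces with Birationally Rigid Finite Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that real projective $n$-space is $G$-birationally rigid for some finite group $G$ exactly when $n=1,2,3$, or $7$. Over the complex numbers, we show that no such group exists if $n\geq 250000$ and $n+1$ is composite. For all $n\geq 250000$, we determine the primitive groups $G$ for which complex projective $n$-space is $G$-solid.
\end{abstract}

\maketitle

Our subject is the following question, where $\Bbbk$ is the field of real or complex numbers:

\begin{question}\label{mainq}
For which $n$ is there a finite group $G\subset\PGL_{n+1}(\Bbbk)$ such that $\PP^n_\Bbbk$ is $G$-birationally rigid?
\end{question}

Rigidity means that $\PP^n_\Bbbk$ is the only $G$-Mori fiber space in its $G$-birational class. Question~\ref{mainq} is the existence part of a question of Cheltsov, Mangolte, and Shramov \cite{CMS}, who ask over both fields for the list of all such groups. Over $\C$, examples are known for $n\leq 5$ and $n=7$. Over $\R$, there are examples for $n=1,2,3,7$, and there are none for $n=4,5,6$ \cite{CMS}.

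To our knowledge, no dimension $n\geq 8$ had been decided over either field. We answer Question~\ref{mainq} completely over $\R$, and for a set of dimensions of density one over $\C$.

\begin{theorem}\label{mainthm}
Let $n$ be a positive integer.
\begin{enumerate}
\item There is a finite group $G$ for which $\PP^n_\R$ is $G$-birationally rigid if and only if $n\in\{1,2,3,7\}$.
\item Suppose that $n\geq 250000$ and that $\PP^n_\C$ is $G$-birationally rigid for a finite group $G$. Then $n+1$ is a prime $p$, and $G$ contains the projective Heisenberg group $(\Z/p)^2$ as a normal subgroup.
\end{enumerate}
\end{theorem}

We deduce this from Theorem~\ref{mainthmfull}, which concerns the weaker property of being $G$-solid. It includes a converse to (2): projective space is $G$-solid for all the groups appearing there. We do not decide whether it is rigid for these groups, and we do not answer Question~\ref{mainq} over $\C$ for $n<250000$. The proof uses the classification of finite simple groups.

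\textit{Outline.} Section~\ref{sect:prelim} collects the facts we need from birational geometry and group theory. Section~\ref{sect:main} reviews earlier work and states the full result. In Section~\ref{sect:invariants}, we give two ways of producing invariants of degree at most $n$, one for each field. Section~\ref{sect:proof} applies them and treats the Heisenberg groups.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation and Mori Fiber Spaces}

Throughout, $N=n+1$, $V=\C^N$, and $G$ is a finite subgroup of $\PGL_N(\Bbbk)$. After conjugating $G$, we may assume that each $g\in G$ has a unitary lift $\hat g\in\GL(V)$. When $\Bbbk=\R$, we take $\hat g\in \mathrm O_N(\R)$. This lift is unique up to sign and preserves $Q(x)=\langle x,x\rangle=\sum x_i^2$. The symmetric and alternating groups are written $\Sy_m$ and $\Alt_m$.

We say that $\PP^n_\Bbbk$ is \textit{$G$-solid} if it is not $G$-birational over $\Bbbk$ to a $G$-Mori fiber space with a base of positive dimension. A $G$-birationally rigid space is $G$-solid. We use two standard obstructions; compare \cite[Section 2]{CMS} and \cite{Kollar}.

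\begin{lemma}\label{obstruction}
Let $n\geq2$. Then $\PP^n_\Bbbk$ is not $G$-solid if either of the following holds:
\begin{enumerate}
\item there is a nonconstant $G$-invariant rational function $f_1/f_2$, where $f_1,f_2$ are forms over $\Bbbk$ of degree at most $n$;
\item $G$ normalizes a connected algebraic subgroup $K\subset\PGL_N$, defined over $\Bbbk$, with $0<\dim K<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the subfield $\Bbbk(f_1/f_2)$, respectively $\Bbbk(\PP^n)^K$, of $\Bbbk(\PP^n)$. It is $G$-stable, and its transcendence degree lies strictly between $0$ and $n$. Take its algebraic closure in $\Bbbk(\PP^n)$ and resolve equivariantly. This gives a $G$-morphism $X\to B$ of smooth projective varieties with connected fibers, where $X$ is $G$-birational to $\PP^n_\Bbbk$ and $0<\dim B<n$.

A general geometric fiber is birational to a hypersurface of degree at most $n$ in the first case, and to a $K$-orbit in the second, by Rosenlicht's theorem. It is therefore uniruled (see \cite{MM} for the first case). So the $G$-equivariant minimal model program over $B$ ends with a $G$-Mori fiber space whose base maps onto $B$ \cite{BCHM,Prokhorov}.
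\end{proof}

\subsection{Finite Subgroups of the Projective Linear Group}

We call $G$ \textit{monomial} if it permutes $N$ points that span $\PP^n_\C$. A primitive group is not monomial.

For a prime $p$ and $k\geq1$, identify $\C^{p^k}$ with the space of functions on $\F_p^k$. The translations and the multiplications by additive characters generate a group $\tilde H_{p,k}$ of order $p^{2k+1}$. Its image $H_{p,k}\cong(\Z/p)^{2k}$ in $\PGL_{p^k}(\C)$ is the \textit{projective Heisenberg group}. We abbreviate $H_{p,1}$ to $H_p$. The following facts are standard:
\begin{itemize}
\item every irreducible elementary abelian subgroup of $\PGL(V)$ is conjugate to some $H_{p,k}$;
\item the lifts of nontrivial elements of $H_{p,k}$ have trace zero;
\item $H_{p,k}$ is its own centralizer, and its normalizer modulo $H_{p,k}$ embeds in $\mathrm{Sp}_{2k}(p)$.
\end{itemize}

The next lemma is a form of Aschbacher's reduction \cite{Aschbacher}. We include a proof in order to keep track of the field of definition.

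\begin{lemma}\label{decomp}
If $n\geq8$, then one of the following holds:
\begin{enumerate}
\item[(a)] $G$ satisfies condition (2) of Lemma~\ref{obstruction};
\item[(b)] $G$ preserves a set $\Sigma$ of $N$ points spanning $\PP^n_\C$;
\item[(c)] $N=m^2$, and $G$ preserves a Segre variety $\Sigma\cong\PP^{m-1}\times\PP^{m-1}$ in $\PP^n_\C$;
\item[(d)] $N=p^k$, and $G$ has a normal subgroup $M$ conjugate over $\C$ to $H_{p,k}$;
\item[(e)] $S\subset G\subset\Aut(S)$ for a nonabelian simple group $S$ acting irreducibly on $V$.
\end{enumerate}
If $\Bbbk=\R$, the set $\Sigma$ in (b) and (c) is stable under complex conjugation.
\end{lemma}

\begin{proof}
The trivial group satisfies (a). Otherwise, let $M$ be a minimal normal subgroup of $G$, and let $\mathcal A\subset\End(V)$ be the span of the lifts of its elements. This is a semisimple algebra, defined over $\Bbbk$ and normalized by $G$. Let $r$ be the dimension of its center. If $r=N$, the center is a diagonal algebra and (b) holds. If $1<r<N$, the units of the center give a torus of dimension $r-1$ in $\PGL_N$, and (a) holds.

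If $r=1$, then $V=W\otimes U$ with $\mathcal A=\End(W)$ and $\dim W>1$. When $\dim U=\dim W$, we get (c). When $1<\dim U\neq\dim W$, the projective linear group of the smaller factor has dimension less than $n$, and we get (a).

We are left with the case where $M$ is irreducible. If $M$ is abelian, then (d) holds. Otherwise $M=S^k$ with $S$ simple. Then $V=W_1\otimes\cdots\otimes W_k$, where the lifts of the $i$th factor span $\End(W_i)$. These subalgebras are defined over $\Bbbk$ and are permuted transitively by $G$, so all $W_i$ have the same dimension $m$. If $k=2$, we get (c). If $k\geq3$, then $\prod\PGL(W_i)$ has dimension $k(m^2-1)<m^k-1$, because $N\neq8$, and we get (a). If $k=1$, a lift of an element centralizing $S$ commutes with the lifts of $S$, because $S$ is perfect. Such a lift is scalar, so (e) holds.
\end{proof}

\subsection{Representations of Simple Groups}

We will quote the following results.

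\begin{theorem}\label{quoted}
Let $S\subset\PGL(V)$ be an irreducible finite nonabelian simple group.
\begin{enumerate}
\item \textup{(Gluck \cite{Gluck93,Gluck95}; see also \cite{GT12})} If $S$ is of Lie type and not alternating, then $|\tr\hat s|\leq\frac{19}{20}N$ for all $1\neq s\in S$.
\item \textup{(Zisser \cite{Zisser})} If $S$ is sporadic and $C$ is a nontrivial conjugacy class, then $C^6=S$.
\item \textup{(Schur \cite{Schur}, Rasala \cite{Rasala})} If $S=\Alt_m$ with $m>50$, then either $V$ is the deleted permutation module or $N\geq m(m-3)/4$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{GT08}}]\label{sym4}
For $m>12$, every finite subgroup of $\GL_m(\C)$ acts reducibly on $\Sym^4\C^m$.
\end{theorem}

We also need a rough bound on group orders. Put
$$\ell=\log_2(2N+1),\qquad \beta(N)=\ell\cdot\max\{2\ell+2,\,32\}.$$

\begin{lemma}\label{orders}
Let $S$ be as in Theorem~\ref{quoted}, with $S$ not alternating and $N>250$. Then $|\Aut(S)|\leq2^{\beta(N)}$. Moreover, $|\Out(S)|$ times the exponent of the Schur multiplier of $S$ is at most $12\ell^3$.
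\end{lemma}

\begin{proof}
Note that $\ell>8$. For the sporadic groups and the Tits group, $|\Aut(S)|<2^{180}$ and the second quantity is at most $24$ \cite{ATLAS}.

Otherwise, $S$ comes from a simple algebraic group of rank $r$ and dimension $D\leq r\max\{2r+1,31\}$, with field parameter $q\geq2$. (For Suzuki and Ree groups, the field has $q^2$ elements.) The Landazuri--Seitz bounds \cite{LS} give $q^r\leq2N+1$. This includes the exceptions in their table, all of which have $q^r<500$. Hence $r\log_2q\leq\ell$.

The group of inner and diagonal automorphisms has order less than $q^D\leq 2^{\ell\max\{2\ell+1,31\}}$. Its index in $\Aut(S)$ is at most $6\log_2q\leq6\ell\leq2^\ell$. This proves the first bound. There are at most $\max\{r+1,4\}$ diagonal outer automorphisms, and the multiplier has exponent at most $\max\{r+1,12\}$. So the second quantity is at most $6\ell(\ell+1)(\ell+4)\leq12\ell^3$.
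\end{proof}

\section{Background and Main Results}\label{sect:main}

The groups for which $\PP^n_\C$ is rigid were classified by Sakovics \cite{Sakovics} for $n=2$ and by Cheltsov and Shramov \cite{CS19} for $n=3$. Cheltsov, Mangolte, and Shramov showed that for $n\geq3$ such a group must be primitive \cite[Theorem A]{CMS}, so that each of these dimensions has only finitely many. They also gave examples for $n=4,5,7$.

Over $\R$, they described the groups that occur for $n=2,3$ and ruled out $n=4,5,6$ \cite[Section 9 and Theorem G]{CMS}. The first version of their paper conjectured that there are no real examples for any $n\geq4$. They later found the following counterexample.

\begin{example}[$n=7$]\label{ex:E8}
Let $G\subset\PGL_8(\R)$ be the image of the Weyl group of $E_8$. Then $\PP^7_\R$ is $G$-birationally rigid \cite[Theorem E]{CMS}. The first invariant that is not a multiple of a power of $Q$ has degree $8$, which is just outside the range of Lemma~\ref{obstruction}.
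\end{example}

Our main result shows that $n=7$ is the only dimension in which their conjecture fails.

\begin{theorem}\label{mainthmfull}
Let $G\subset\PGL_{n+1}(\Bbbk)$ be a finite group.
\begin{enumerate}
\item If $\Bbbk=\R$ and $n\geq8$, then $\PP^n_\R$ is not $G$-solid.
\item If $\Bbbk=\C$, $n\geq250000$, and $G$ is not monomial, then $\PP^n_\C$ is $G$-solid if and only if $n+1$ is a prime $p$ and $G$ has a normal subgroup conjugate to $H_p$.
\item If $\Bbbk=\C$, $n+1$ is any prime $p$, and $G$ contains $H_p$, then $\PP^n_\C$ is $G$-solid.
\end{enumerate}
\end{theorem}

Theorem~\ref{mainthm}(1) follows from part (1), the results of \cite{CMS} for $2\leq n\leq7$, and the trivial case $n=1$. Theorem~\ref{mainthm}(2) follows from part (2) and \cite[Theorem A]{CMS}.

\begin{example}[$n+1$ prime]
The groups in part (2) occur for every prime $p$. Indeed, a set of $p$ spanning points preserved by $H_p$ is the fixed locus of one of its $p+1$ subgroups of order $p$. The normalizer $G$ of $H_p$ has $G/H_p\cong\mathrm{SL}_2(p)$ and permutes these subgroups transitively. So $G$ is not monomial.
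\end{example}

\begin{remark}
\begin{enumerate}
\item The closest result on invariants is Tiep's proof of Thompson's conjecture \cite{Tiep}: every finite subgroup of $\GL_N(\C)$ has a semi-invariant of degree at most $CN$, for a large absolute constant $C$. Like that paper, we reduce to nearly simple groups and estimate characters of symmetric powers. Here we need two independent semi-invariants, and their degree must be less than $N$.
\item The function $\Delta$ of Section~\ref{subsect:complex}, and its use together with Gluck's bound, come from Guralnick and Tiep \cite{GT12}. Lemma~\ref{smallorbit} is the argument behind the Delsarte--Goethals--Seidel bound for spherical designs \cite{DGS}.
\item Part (3) starts from the congruence that Cheltsov and Shramov used to show that $\C^p/\tilde H_{p,1}$ is weakly exceptional for odd $p$ \cite{CS14}. We combine it with the integrality of the Todd class in dimensions below $p-1$, in the manner of \cite{ELW,Haution}.
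\item We have not tried to optimize the number $250000$.
\end{enumerate}
\end{remark}

\section{Finding Invariants of Small Degree}\label{sect:invariants}

This section gives conditions under which Lemma~\ref{obstruction}(1) applies.

\subsection{Real Groups with a Short Orbit}

Let
$$T(N)=\binom{n+\lfloor n/2\rfloor}{n}$$
be the dimension of the space of forms of degree $\lfloor n/2\rfloor$ on $V$.

\begin{lemma}\label{smallorbit}
Let $\Bbbk=\R$. Suppose that the $G$-orbit of some real point lies on a complex hypersurface of degree $k\leq n/2$. Then condition (1) of Lemma~\ref{obstruction} holds. In particular, it holds if some orbit in $\PP^n(\R)$ has fewer than $T(N)$ points.
\end{lemma}

\begin{proof}
The real or imaginary part of the equation is a nonzero real form $f$ vanishing on the orbit. The form $F(x)=\sum_{g\in G}f(\hat gx)^2$ is nonzero, is invariant under all $\hat g$, and has a nontrivial real zero. Hence $F/Q^k$ is a nonconstant invariant function, and $2k\leq n$.
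\end{proof}

\begin{proposition}\label{realsimple}
Let $\Bbbk=\R$ and $n\geq8$, and let $G$ be as in Lemma~\ref{decomp}(e). Then $G$ has an orbit in $\PP^n(\R)$ with fewer than $T(N)$ points.
\end{proposition}

\begin{proof}
It is enough to find a subgroup $P\subset S$ that fixes a real point and satisfies $|\Aut(S)|/|P|<T(N)$. If $S=\Alt_{N+1}$ acts on its deleted permutation module, take $P=\Alt_N$, which gives $2(N+1)<T(N)$. We exclude this case from now on.

\smallskip
\noindent\textbf{Case 1: $N>250$.}
We claim that $P=1$ works. With $k=\lfloor n/2\rfloor\geq125$, we have
$$T(N)\geq\binom{3k}{k}\geq\frac{(27/4)^k}{3k+1}\geq6^k>2^{5N/4}.$$
If $S$ is not alternating, apply Lemma~\ref{orders} and the inequality $\beta(N)<5N/4$. The latter holds since $\beta(251)<288$ and $\beta(N)/N$ is decreasing. If $S=\Alt_m$ with $m\leq50$, then $|\Aut(S)|<2^{215}$. If $m>50$, then Theorem~\ref{quoted}(3) gives
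$$\log_2m!<m\log_2m\leq\tfrac5{16}m(m-3)\leq5N/4.$$

\noindent\textbf{Case 2: $9\leq N\leq250$.}
Let $L$ be the derived subgroup of the preimage of $S$ in $\mathrm O_N(\R)$. It is quasisimple, and $V$ is a faithful irreducible $L$-module with Frobenius--Schur indicator $+1$. Hiss and Malle \cite{HM} list all irreducible representations of quasisimple groups of dimension at most $250$, with their indicators. Among the representations in characteristic zero with indicator $+1$, those with $N\geq9$ and $|\Aut(S)|\geq T(N)$ are the ones in Table~\ref{realtable}, apart from the deleted permutation modules. For all the others, $P=1$ works.

\begin{table}[ht]
\centering\small
\begin{tabular}{c|c|c|c|c}
$N$ & $T(N)$ & $L$ & $P$ & $|\Aut(S)|/|P|$\\ \hline
9 & 495 & $\PSL_2(8),\ \Alt_6,\ \PSL_2(17)$ & Sylow $2$ & $189,\ 180,\ 306$\\
10 & 715 & $\Alt_6,\ \PSL_2(11)$ & $(\Z/2)^2$ & $360,\ 330$\\
10 & 715 & $M_{11}$ & $M_{10}$ & $11$\\
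11 & 3003 & $M_{11},\ M_{12}$ & Sylow $2$ & $495,\ 2970$\\
12 & 4368 & $\PSL_3(3)$ & $(\Z/2)^2$ & $2808$\\
12 & 4368 & $2.M_{12}$ & $M_{11}$ & $24$\\
13 & 18564 & $\PSL_2(25),\ \PSp_4(5)$ & Sylow $5$ & $1248,\ 14976$\\
14 & 27132 & $\Alt_8$ & $(\Z/2)^2$ & $10080$\\
14 & 27132 & $G_2(3)$ & $\PSL_3(3)$ & $1512$\\
14 & 27132 & $J_2$ & $2^{1+4}{:}\Alt_5$ & $630$\\
15 & 116280 & $\mathrm{Sp}_6(2)$ & Sylow $2$ & $2835$\\
16 & 170544 & $2.\Alt_{10}$ & $\PSL_2(8)$ & $7200$\\
18 & 1081575 & $\mathrm{Sp}_4(4)$ & $(\Z/2)^2$ & $979200$\\
22 & 44352165 & $HS,\ McL,\ \PSU_6(2)$ & $M_{22}$ & $200,\ 4050,\ 124416$\\
23 & 193536720 & $M_{24},\ Co_3,\ Co_2$ & $M_{23}$ & $24,\ 48600,\ 4147200$\\
24 & 286097760 & $2.Co_1$ & $Co_2$ & $98280$
\end{tabular}
\medskip
\caption{The real representations for which the order of $\Aut(S)$ alone does not give a short orbit.}
\label{realtable}
\end{table}

In each row, the last column is smaller than $T(N)$. Also, $P$ lifts to $L$, because either $L=S$ or $P$ has trivial Schur multiplier. It remains to check that $P$ preserves a real line. The subgroups and characters below can be found in \cite{ATLAS}.
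\begin{itemize}
\item A real irreducible representation of a group of prime power order has dimension $1$ or even dimension. This settles the rows with Sylow subgroups, where $N$ is odd.
\item Commuting real involutions have a common real eigenvector. This settles the rows with $P=(\Z/2)^2$.
\item For $P=M_{11}$, $\PSL_3(3)$, $M_{22}$, $M_{23}$, $Co_2$, the nontrivial irreducible degrees not exceeding $N$ form the sets $\{10,11\}$, $\{12,13\}$, $\{21\}$, $\{22\}$, $\{23\}$, respectively. In no case is $N$ a sum of such degrees, so $P$ fixes a nonzero vector.
\item The real $10$-dimensional module of $M_{11}$ is a constituent of the permutation module on the cosets of $M_{10}$. Both $14$-dimensional modules of $J_2$ occur in the permutation module on the $315$ cosets of $P$, which has constituents of degrees $1,14,14,36,90,160$.
\item For $2.\Alt_{10}$, let $P=\PSL_2(8)$ act on nine of the ten letters. It has $1,63,56,216,168$ elements of orders $1,2,3,7,9$. The basic spin character takes the values $16,0,-2,2,1$ on their lifts. The average of these values over $P$ is $1$, so $P$ fixes a nonzero vector.
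\end{itemize}
Since the representations are real, the fixed vectors can be taken to be real.
\end{proof}

\subsection{A Character Estimate for Complex Groups}\label{subsect:complex}

Now let $\Bbbk=\C$, and let $\hat G$ be the group of all unitary lifts of elements of $G$. Define $e(G)$ to be the number of scalar matrices in $[\hat G,\hat G]$. This is the order of the class of the projective representation $V$ in $H^2(G,\C^*)$. Taking determinants shows that $e(G)$ divides $N$. For $g\in G$, put
$$\Delta(g)=N-|\tr\hat g|.$$
In the Hilbert--Schmidt norm, $2\Delta(g)=\min_{|\lambda|=1}\|\hat g-\lambda I\|^2$. So $\sqrt\Delta$ is subadditive and is invariant under conjugation and inversion. In particular,
\begin{equation}\label{delta}
\Delta([g,h])\leq4\Delta(g),\qquad \Delta(g_1\cdots g_c)\leq c^2\Delta(g)\ \text{ if all $g_i$ are conjugate to $g$.}
\end{equation}

\begin{proposition}\label{molien}
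Suppose that $G\neq1$, that $e(G)<N$, and that
$$\Delta(g)\geq2\log_2(8N|G|)\quad\text{for all }1\neq g\in G.$$
Then condition (1) of Lemma~\ref{obstruction} holds.
\end{proposition}

\begin{proof}
Let $d=N-e(G)$, so that $N/2\leq d\leq n$. Let $h(g)$ be the trace of $\hat g$ on $\Sym^dV$, and let $h_0=\binom{n+d}{d}$ be the dimension of this space. Since $h(g)$ is the coefficient of $t^d$ in $\det(I-t\hat g)^{-1}$, Cauchy's estimate gives
$$|h(g)|\leq\rho^{-d}\max_{|t|=\rho}|\det(I-t\hat g)|^{-1}\qquad(0<\rho<1).$$
For $|t|=\rho$, write the eigenvalues of $t\hat g$ as $\rho e^{i\theta_j}$ and put $c_j=\cos\theta_j$. Then $\sum(1-c_j)\geq\Delta(g)$. The function $c\mapsto\frac12\log(1+\rho^2-2\rho c)$ is concave on $[-1,1]$, so
$$\log|1-\rho e^{i\theta_j}|\geq\log(1-\rho)+\frac{1-c_j}{2}\log\frac{1+\rho}{1-\rho}.$$
Summing over $j$, we obtain
$$|h(g)|\leq\rho^{-d}(1-\rho)^{-N}\left(\frac{1-\rho}{1+\rho}\right)^{\Delta(g)/2}.$$

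Take $\rho=d/(n+d)$. Then $h_0\rho^d(1-\rho)^n$ is the largest of the $n+d+1$ terms in the binomial expansion of $(\rho+(1-\rho))^{n+d}$, so it is at least $1/(2N)$. Also $(1-\rho)^{-1}\leq2$ and $(1+\rho)/(1-\rho)=(n+2d)/n\geq2$. For $g\neq1$, we conclude that
\begin{equation}\label{hbound}
|h(g)|\leq4N\,2^{-\Delta(g)/2}h_0\leq\frac{h_0}{2|G|}.
\end{equation}

Since $e(G)$ divides $d$, the character $\lambda I\mapsto\lambda^d$ extends to a unitary character $\psi$ of $\hat G$. Then $\psi^{-1}\otimes\Sym^dV$ is a linear representation of $G$. By \eqref{hbound}, its space of invariants has dimension at least $h_0/(2|G|)$. Since $d\leq n$, we have $h_0\geq2^d\geq2^{N/2}$, and the hypothesis gives $2^{N/2}\geq8N|G|$. So this dimension is at least $2$. Dually, there are two independent semi-invariant forms of degree $d$ with the same character. Their ratio is the required function.
\end{proof}

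\begin{proposition}\label{estimates}
Let $N>250000$. Suppose that $G$ is as in Lemma~\ref{decomp}(d) with $k\geq2$, or as in Lemma~\ref{decomp}(e). Exclude the case where $S=\Alt_m$ and $V$ is the restriction of a linear representation of $\Sy_m$. Then
$$e(G)<N,\qquad|G|\leq2^{\beta(N)},\qquad\Delta(g)\geq N/144\ \text{ for all }g\neq1.$$
\end{proposition}

\begin{proof}
We have $\ell>18$, so $\beta(N)=\ell(2\ell+2)$. In case (e), the lifts of $S$ span $\End(V)$, so $|S|\geq N^2>6\cdot10^{10}$. This rules out the Tits group and $\Alt_m$ for $m\leq14$.

\smallskip
\noindent\textbf{Normalizers of Heisenberg groups.}
Assume that $M=H_{p,k}$. Nontrivial elements of $M$ have $\Delta=N$. Any $g\notin M$ has a nontrivial commutator with some element of $M$, so $\Delta(g)\geq N/4$ by \eqref{delta}. Further, $|G|\leq p^{2k}|\mathrm{Sp}_{2k}(p)|\leq N^{2k+3}\leq2^{\beta(N)}$, since $k\leq\log_2N\leq\ell-1$.

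Let $E=\Q(e^{2\pi i/p})$ if $p$ is odd, and $E=\Q(i)$ if $p=2$. The $E$-span of $\tilde H_{p,k}$ is the algebra of $N\times N$ matrices over $E$. For $g\in G$ and $h\in\tilde H_{p,k}$, we have $\hat gh\hat g^{-1}=\lambda h'$ with $h'\in\tilde H_{p,k}$. Taking $p$th powers gives $\lambda^p=1$ for odd $p$ and $\lambda^2=\pm1$ for $p=2$. So $\lambda\in E$, and $\hat g$ normalizes this algebra. By the Skolem--Noether theorem, a scalar multiple of $\hat g$ lies in $\GL_N(E)$. Hence $[\hat G,\hat G]\subset\GL_N(E)$, and its scalars are $N$th roots of unity in $E$. Thus $e(G)$ divides $p$ or $4$, and $e(G)<N$.

\smallskip
\noindent\textbf{Groups of Lie type and sporadic groups.}
The bound on $|G|$ is Lemma~\ref{orders}. By restriction and corestriction, $e(G)$ divides $[G:S]$ times the exponent of the Schur multiplier of $S$. So $e(G)\leq12\ell^3<N$.

Let $1\neq s\in S$. If $S$ is of Lie type, then $\Delta(s)\geq N/20$ by Theorem~\ref{quoted}(1). If $S$ is sporadic, Burnside's theorem on zeros of characters gives an element of $S$ with $\Delta=N$. It is a product of six conjugates of $s$ by Theorem~\ref{quoted}(2), so $\Delta(s)\geq N/36$. Every $1\neq g\in G$ has a nontrivial commutator with some element of $S$, and therefore $\Delta(g)\geq N/144$.

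\smallskip
\noindent\textbf{Alternating groups.}
Here $m\geq15$, so $G\subset\Sy_m$ and $e(G)\leq4$. We first show that a $3$-cycle $c$ satisfies
\begin{equation}\label{threecycle}
\Delta(c)\geq N/4.
\end{equation}
Suppose that $V$ is a faithful module of the double cover of $\Alt_m$. A lift of $(12)(34)$ is conjugate to its negative, so it has trace zero. Since $(12)(34)$ is a product of two $3$-cycles, \eqref{threecycle} follows from \eqref{delta}.

Otherwise, $V$ is one of the two constituents of the restriction to $\Alt_m$ of the $\Sy_m$-module of a self-conjugate partition. The two constituents have the same trace at $c$. On the $\Sy_m$-module, the sum of the $m(m-1)(m-2)/3$ three-cycles acts as the scalar $\sum\kappa^2-\binom m2$, where $\kappa$ runs over the contents of the boxes of the partition. This is the standard identity for the sum of the squares of the Jucys--Murphy elements. Self-conjugacy gives $|\kappa|\leq(m-1)/2$. Hence
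$$-\frac12\leq\frac{\tr(c|_V)}N\leq\frac{3(m-3)}{4(m-2)}<\frac34,$$
where the lower bound holds because $c$ has order $3$. This proves \eqref{threecycle}.

Given $1\neq g\in G$, choose a $3$-cycle $c_1$ with $[g,c_1]\neq1$. This commutator moves at most six letters. If $c_2$ is a $3$-cycle moving exactly one of those letters, then $[[g,c_1],c_2]$ is a $3$-cycle. So $\Delta(g)\geq N/64$.

Finally, we bound $m$. Choose $r=\lfloor m/3\rfloor$ disjoint $3$-cycles. Their lifts of order $3$ in the quasisimple cover generate a group $A\cong(\Z/3)^r$. By \eqref{threecycle}, each generator has the eigenvalue $1$ with multiplicity at most $5N/6$. So some character of $A$ occurring in $V$ is nontrivial on exactly $j$ generators, with $j\geq r/6$. The normalizer in $\Sy_m$ permutes and inverts the $3$-cycles arbitrarily, and its even part permutes the characters occurring in $V$. Therefore
$$2N\geq\binom rj2^j\geq(2r/j)^j\geq12^{r/6}.$$
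The last inequality holds because $j\log(2r/j)$ is concave on $[r/6,r]$. It follows that $m\leq3r+2\leq5.2\ell$. Since $\ell>18$, we get $\log_2|G|\leq5.2\ell\log_2(5.2\ell)\leq\beta(N)$.
\end{proof}

\section{Completing the Proof of the Main Theorem}\label{sect:proof}

We now prove the three parts of Theorem~\ref{mainthmfull}.

\subsection{The Real Case}

Part (1) follows from Lemma~\ref{obstruction} and the next statement.

\begin{proposition}\label{realcase}
If $n\geq8$, every finite group $G\subset\PGL_N(\R)$ satisfies one of the two conditions of Lemma~\ref{obstruction}.
\end{proposition}

\begin{proof}
We go through the cases of Lemma~\ref{decomp}. In case (a) there is nothing to prove. Case (e) follows from Proposition~\ref{realsimple} and Lemma~\ref{smallorbit}.

\smallskip
\noindent\textbf{Cases (b) and (c).}
Choose a vector $v$ representing a point of $\Sigma$, scaled so that $v+\bar v\neq0$. Every point in the orbit of the real point $[v+\bar v]$ lies in the span of two points of $\Sigma$. All such points lie on a cubic hypersurface. In case (b), we can take the product of three coordinates adapted to $\Sigma$. In case (c), we have $m\geq3$, and we can take a $3\times3$ minor. Since $3\leq n/2$, Lemma~\ref{smallorbit} applies.

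\smallskip
\noindent\textbf{Case (d).}
Commutators of the real lifts of elements of $M$ are real scalars, so $p=2$ and $N\geq16$. These lifts commute or anticommute in pairs. They square to $\pm I$, so each is symmetric or skew-symmetric. Consider the invariant form of degree $8$
$$F(x)=\sum_{h\in M}\langle\hat hx,x\rangle^2\left(Q(x)^2-\langle\hat hx,x\rangle^2\right).$$
(The invariants of this degree are well known; see \cite{NRS}.) Each summand is nonnegative on $\R^N$. The lifts span $\End(V)$, so one of them is symmetric and not scalar, and its summand is not identically zero. Thus $F\neq0$.

Choose a maximal family of commuting symmetric lifts, and let $x$ be a common real unit eigenvector. If $\hat h$ belongs to the family, then $\langle\hat hx,x\rangle=\pm1$. Otherwise, $\hat h$ is skew-symmetric or anticommutes with a member of the family, and $\langle\hat hx,x\rangle=0$. So $F(x)=0$, and the invariant function $F/Q^4$ is not constant.
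\end{proof}

\subsection{The Complex Case}

We prove the ``only if'' direction of part (2). The other direction is a special case of part (3). Let $N>250000$, and suppose that $G$ is not monomial and $\PP^n_\C$ is $G$-solid. Then cases (a) and (b) of Lemma~\ref{decomp} do not occur. We must rule out (c), (e), and (d) with $k\geq2$.

\smallskip
\noindent\textbf{Case (c).}
Identify $V$ with the space of $m\times m$ matrices, so that $\Sigma$ is the locus of matrices of rank one. Note that $m>500$. The group $G$ preserves the hypersurface $\det=0$, whose complement is $\PGL_m(\C)$. A subgroup $G_0\subset G$ of index at most $2$ acts by maps $x\mapsto axb^{-1}$, where $a$ and $b$ lie in finite subgroups $G_1$ and $G_2$ of $\PGL_m(\C)$.

Let $A_j$ be the irreducible $\PGL_m$-module of highest weight $(j,0,\ldots,0,-j)$. It is self-dual, and
$$\End(\Sym^j\C^m)=A_0\oplus\cdots\oplus A_j.$$
By Theorem~\ref{sym4}, each $G_i$ fixes a nonzero vector in one of $A_1,\ldots,A_4$. The ring $\bigoplus_jA_j$ is the homogeneous coordinate ring of the variety of point-hyperplane flags, so it is a domain. Taking powers, we find a nonzero $G_i$-fixed vector $u_i\in A_{12}$ for $i=1,2$.

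Using the invariant bilinear form on $A_{12}$, define
$$\varphi(x)=(u_1,x\cdot u_2),\qquad x\in\PGL_m(\C).$$
This regular function is $G_0$-invariant. It is not constant, because $A_{12}$ is irreducible and nontrivial. Since $A_{12}\subset\End(\Sym^{12}\C^m)$, Cramer's rule shows that $\varphi=F/\det^{12}$ for a form $F$ of degree $12m$.

If $G\neq G_0$, choose $\sigma\in G\setminus G_0$ and replace $\varphi$ by the $G$-invariant function $\varphi\cdot(\varphi\circ\sigma)$. It is still nonconstant, because every invertible regular function on $\PGL_m$ is constant. In either case, we have an invariant ratio of forms of degree at most $24m\leq n$. This contradicts Lemma~\ref{obstruction}.

\smallskip
\noindent\textbf{Cases (d) and (e).}
Suppose first that $S=\Alt_m$ and that $V$ is the restriction of a linear representation of $\Sy_m$. The normalizer of $S$ in $\PGL(V)$ embeds in $\Aut(S)=\Sy_m$, so it is the image of this representation. Hence $G$ is conjugate to a subgroup of $\PGL_N(\R)$. Proposition~\ref{realcase} gives a contradiction, since both conditions of Lemma~\ref{obstruction} persist over $\C$.

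In the remaining cases, other than (d) with $k=1$, Proposition~\ref{estimates} applies. For $N>250000$, we have
$$\frac N{144}\geq2\log_2(8N)+2\beta(N).$$
Indeed, at $N=250001$ the left side exceeds $1736$ and the right side is less than $1552$, and the right side divided by $N$ is decreasing. So the hypotheses of Proposition~\ref{molien} hold, and $\PP^n_\C$ is not $G$-solid. Only case (d) with $k=1$ survives, as claimed.\qed

\subsection{The Heisenberg Groups}

It remains to prove part (3). Suppose that $G\supset H_p$ and that $\PP^{p-1}_\C$ is $G$-birational to a $G$-Mori fiber space over a base of dimension $b$, where $0<b<p-1$. By equivariant resolution, there are $G$-morphisms of smooth projective varieties
$$\PP^{p-1}\xleftarrow{\ \pi\ }X\xrightarrow{\ f\ }B,$$
with $\pi$ birational and $\dim B=b$, such that a general fiber $F$ of $f$ is birational to a terminal Fano variety. Kawamata--Viehweg vanishing gives $\chi(\OO_F)=1$. Since $B$ is unirational, we also have $\chi(\OO_B)=1$. We will show that $p$ divides every Chern number of $B$.

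The group $\tilde H_{p,1}$ acts on $\mathcal L=\pi^*\OO(1)$, and its center acts by a faithful character. Let $\mathcal E$ be an $H_p$-linearized vector bundle on $X$, and let $t$ be an integer prime to $p$. Then the center acts by a faithful character on each $H^i(X,\mathcal E\otimes\mathcal L^t)$. Every irreducible $\tilde H_{p,1}$-module with this property has dimension $p$. Therefore
\begin{equation}\label{congruence}
p\mid\chi(X,\mathcal E\otimes\mathcal L^t)\qquad\text{for }t=1,\ldots,p-1.
\end{equation}

Let $y_1,\ldots,y_b$ be the Chern roots of the tangent bundle of $B$. The $i$th elementary symmetric function of the classes $1-e^{-y_j}$ equals $c_i(B)$ plus terms of higher degree. It is also an integer combination of the Chern characters of the bundles $\Omega^j_B$. Now let $c$ be a monomial of total degree $b$ in the Chern classes of $B$. Multiplying these combinations, we obtain an integer combination $\xi$ of tensor products of the $\Omega_B^j$ with $\ch(\xi)=c$. All these bundles are naturally $H_p$-linearized.

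The class $f^*c$ equals $\deg(c)[F]$ in rational cohomology, and $F$ has trivial normal bundle. So the Hirzebruch--Riemann--Roch theorem gives
$$P(t):=\chi(X,f^*\xi\otimes\mathcal L^t)=\deg(c)\,\chi(F,\mathcal L^t|_F).$$
This polynomial has degree at most $\dim F\leq p-2$, and hence
$$\sum_{t=0}^{p-1}(-1)^t\binom{p-1}{t}P(t)=0.$$
By \eqref{congruence}, $p$ divides $P(1),\ldots,P(p-1)$. It therefore divides $P(0)=\deg(c)\,\chi(\OO_F)=\deg(c)$.

Finally, the coefficients of $y/(1-e^{-y})$ in degrees less than $p-1$ have denominators prime to $p$. Since $b<p-1$, the Todd polynomial expresses $\chi(\OO_B)$ as a combination of Chern numbers with denominators prime to $p$. Thus $p$ divides $\chi(\OO_B)=1$. This contradiction completes the proof of Theorem~\ref{mainthmfull}.\qed

\end{document}
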